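\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Xan{X^{\mathrm{an}}}
\def\cH{\mathcal{H}}
\def\bH{\overline{\mathcal{H}}}
\def\cP{\mathcal{P}}
\def\cD{\mathcal{D}}
\def\nm{\|\cdot\|}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}

\begin{document}
\title{The non-Archimedean Minkowski problem\\ for big line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The non-Archimedean Minkowski problem, or Calabi--Yau problem, asks which measures on the Berkovich space of a projective variety are Monge--Amp\`ere measures. We solve it for every big line bundle over every complete non-Archimedean field. A Radon probability measure is the Monge--Amp\`ere measure of a potential of full mass if and only if it vanishes on pluripolar sets, and the potential is unique up to a constant. The equation $\MA(\varphi)=e^{p\varphi}\mu$ is also uniquely solvable for $p>0$. No energy condition, smoothness or resolution of singularities is assumed. The proof adapts the method used by Ai, Yang and Ye for unbounded convex sets.
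\end{abstract}

\section{Introduction}

The classical Minkowski problem asks which measures on the sphere are surface area measures of convex bodies. Aleksandrov's solution rests on the fact that this measure is the derivative of the volume of a Wulff shape. For unbounded convex sets, the normals range over a noncompact set and the volume may be infinite. Building on the work of Schneider \cite{Sch18,Sch21}, Ai, Yang and Ye \cite{AYY} treat the $L_p$ dual Minkowski problem for such sets in three steps. They first optimize over Wulff shapes when the measure has compact support. They then exhaust a general measure by such pieces, using the mass to control the size of the approximate solutions. For uniqueness, they dilate one solution until it meets the other and apply a comparison lemma in the style of Zhao \cite{Zhao}. We apply this scheme to a problem in non-Archimedean geometry.

The problem is modelled on the complex Monge--Amp\`ere equation. In a K\"ahler class, Guedj and Zeriahi \cite{GZ} proved that the Monge--Amp\`ere measures of potentials of full mass are exactly the measures of the right total mass that vanish on pluripolar sets. Dinew \cite{Din} proved uniqueness. Boucksom, Eyssidieux, Guedj and Zeriahi \cite{BEGZ} extended both results to big classes.

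The non-Archimedean equation was proposed by Kontsevich and Tschinkel. For an ample line bundle on a smooth variety over a discretely valued field of residue characteristic zero, it was solved by Boucksom, Favre and Jonsson \cite{BFJ15}; an algebraicity hypothesis was removed in \cite{BGJKM}. Versions in positive and mixed characteristic, assuming resolution of singularities, appear in \cite{GJKM,FGK}. Yuan and Zhang \cite{YZ} proved uniqueness of continuous solutions. Boucksom and Jonsson treated measures of finite energy in ample classes. They solved the equation over trivially valued fields under the envelope property \cite{BJ22}, and described these measures by a completion over any field \cite{BJ23}. The envelope property has recently been proved for unibranch varieties over several classes of fields by Wu \cite{Wu} and by Fang, Han and Xia \cite{FHX}.

Much less is known in big classes. The strongest result we know of is due to Reboulet and Wu \cite{RW}, who extend work of Boucksom--Jonsson \cite{BJK} and of Dervan--Reboulet. Using Okounkov bodies, they prove existence and uniqueness results for measures on finitely many quasimonomial valuations. Their ground field is algebraically closed, trivially valued and of characteristic zero. Our aim is the full analogue of the theorem of \cite{BEGZ}.

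Let $K$ be a complete non-Archimedean field, possibly trivially valued. Let $X$ be a geometrically integral projective $K$-variety of dimension $n\geq1$, with Berkovich space $\Xan$. Let $L$ be a big line bundle, with a reference metric fixed in Section \ref{s2}, and put $W_m=H^0(X,mL)$. More generally, $W=\bigoplus W_m$ may be any graded subalgebra of $\bigoplus H^0(X,mL)$ such that $W_m$ defines a birational map for all large $m$. This includes the section rings of big $\R$-divisors on normal varieties.

The role of the normals is played by the set $\Omega\subset\Xan$ of quasimonomial (Abhyankar) absolute values on $K(X)$. A \emph{potential} is a function $\varphi:\Omega\to\R$ that is the pointwise limit of a net of functions
\begin{equation}\label{FS}
\frac1m\max_{1\le i\le r}\big(\log|s_i|+c_i\big),\qquad s_i\in W_m\setminus\{0\},\quad c_i\in\R .
\end{equation}
The letter $\omega$ will always denote a nonempty finite subset of $\Omega$. Limits in $\omega$ are taken along the directed set of all such subsets. A function $g$ on $\omega$ defines norms
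\begin{equation}\label{wulff}
\|s\|_{\omega,g}=\max_{x\in\omega}|s(x)|e^{-mg(x)},\qquad s\in W_m .
\end{equation}
Their unit balls are our Wulff shapes, and adding a constant to $g$ dilates them. Let $V_\omega(g)$ be their normalized asymptotic logarithmic volume; see \eqref{V}. We show that $V_\omega$ is differentiable. Its gradient is a probability measure $\MA_\omega(g)$ on $\omega$. In analogy with \cite{GZ}, a potential $\varphi$ has \emph{full mass} if
\begin{equation}\label{full}
\lim_{t\to\infty}\ \limsup_\omega\ \MA_\omega(\varphi)(\{\varphi<-t\})=0 .
\end{equation}
In that case the weak limit $\MA(\varphi)=\lim_\omega\MA_\omega(\varphi)$ exists on $\Xan$. This operator extends the normalized Chambert-Loir measure and is continuous along decreasing nets (Proposition \ref{agree}).

\vskip 2mm\noindent\textbf{The non-Archimedean Minkowski problem:} \emph{Which Radon probability measures $\mu$ on $\Xan$ have the form $\mu=\MA(\varphi)$ for a potential $\varphi$ of full mass? Does $\mu$ determine $\varphi$?}
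\vskip 2mm

We call $\mu$ \emph{non-pluripolar} if it vanishes on pluripolar Borel sets.

\begin{theorem}\label{exist}
A Radon probability measure $\mu$ on $\Xan$ equals $\MA(\varphi)$ for some potential $\varphi$ of full mass if and only if $\mu$ is non-pluripolar.
\end{theorem}

\begin{theorem}\label{unique}
If $\varphi,\psi$ are potentials of full mass with $\MA(\varphi)=\MA(\psi)$, then $\psi-\varphi$ is constant.
\end{theorem}

A potential has well-defined values almost everywhere for any non-pluripolar measure (Section \ref{s5}). The next result corresponds to the range $p<q$ in \cite{AYY}, and to the Aubin--Yau equation in complex geometry.

\begin{theorem}\label{twist}
Let $\mu$ be a non-pluripolar Radon probability measure and let $p>0$. There is exactly one potential $\varphi$ of full mass with $\MA(\varphi)=e^{p\varphi}\mu$.
\end{theorem}

Since measures of infinite energy are allowed, these results are, to our knowledge, new even for ample $L$ in the settings of \cite{BFJ15} and \cite{BJ22}. Potentials are the usual plurisubharmonic (psh) functions in the setting of \cite{BFJ15}. The same is true for big $L$ on a unibranch variety over an algebraically closed trivially valued field (Remark \ref{psh}). In general this identification depends on the envelope property, which the proofs of the three theorems neither use nor establish. We make no claim about continuity of solutions on $\Xan$. Corollary \ref{bounded} gives a condition under which they have minimal singularities.

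The main new tool is a second order estimate for $V_\omega$ that is independent of $\omega$ and $g$ (Lemma \ref{second}). It is proved by multiplying $W_m$ by a rational function. Together with a comparison lemma, it gives a stability estimate that survives exhaustion. In the ample case, uniform differentiability and its use on maximizing sequences are due to Boucksom and Jonsson \cite{BJ22,BJ23}, who argue by intersection theory. Approximation by finitely many valuations appears in \cite{BJK}. The concave transform that we use is that of Boucksom and Chen \cite{BC}; see also \cite{CM}.

Section \ref{s2} collects the background, and Section \ref{s3} constructs the Monge--Amp\`ere measure. Theorem \ref{exist} is proved in Section \ref{s4}, and Theorems \ref{unique} and \ref{twist} in Section \ref{s5}.

\section{Background and Preliminaries}\label{s2}

General references are \cite{Ber,BE}. Write $N_m=\dim W_m$ and $t_+=\max\{t,0\}$.

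Fix a very ample line bundle $A$ whose section ring is generated in degree one, with $A-L$ globally generated. Choose bases of $H^0(A)$ and $H^0(A-L)$. Metrize each of the two bundles so that the largest absolute value of a basis section is $1$ at every point, and give $L$ the difference metric. Let $\cH$ be the set of continuous functions
\[
\frac1k\max_i\big(\log|a_i|+c_i\big)
\]
on $\Xan$, where the finitely many sections $a_i\in H^0(kA)$ have no common zero. It contains the constants and is stable under maxima, addition of constants and rational convex combinations. Its $\mathbb Q$-span $\PL$ is dense in $C(\Xan)$ \cite[\S5]{BE}. Each element of $\PL$ is an integer multiple of some $u-v$ with $u,v\in\cH$ and $|u-v|\le1$. A set is \emph{pluripolar} if it lies in $\{u=-\infty\}$, where $u\not\equiv-\infty$ is the limit of a decreasing net in $\cH$.

Let $\bH$ be the closure of $\cH$ in the product space $\R^\Omega$, and let $\cP$ be the set of potentials. Both sets are closed, convex, and stable under maxima and addition of constants. If $\psi$ has the form \eqref{FS}, then $\max\{\psi,c\}\in\cH$ for all $c\in\R$. Hence $\cP\subset\bH$. Our test functions form the set
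\[
\cD=\{u-v:\ u,v\in\bH,\ |u-v|\le1\}.
\]
For $u,v\in\bH$ we have
\begin{equation}\label{trunc}
\min\{(u-v)_+,1\}=\max\{u,v\}-\max\{u-1,v\}\in\cD .
\end{equation}

For Radon probability measures on $\Xan$, put
\[
d(\mu,\nu)=\sup\Big\{\int(u-v)\,d(\mu-\nu):\ u,v\in\cH,\ |u-v|\le1\Big\}.
\]
This is a metric bounded by the total variation norm, and $d$-convergence implies weak convergence. It is weakly lower semicontinuous, hence complete by weak compactness. If $\mu,\nu$ have finite support in $\Omega$, then
\begin{equation}\label{dD}
\Big|\int f\,d(\mu-\nu)\Big|\le d(\mu,\nu)\qquad\text{for all }f\in\cD .
\end{equation}
To see this, approximate $u,v\in\bH$ on the supports by elements of $\cH$, and note that $\max\{u,v-1\}-\max\{v,u-1\}$ is the truncation of $u-v$ to $[-1,1]$.

Next we recall some linear algebra \cite[\S\S1--2]{BE}. Fix an algebraically closed, spherically complete extension $K'$ of $K$ with value group $\R_{>0}$. Ultrametric norms on finite dimensional spaces are extended to $K'$ by the tensor product norm, without change of notation. This preserves inequalities, finite maxima and submultiplicativity. Over $K'$, any two norms $\nm,\nm'$ have a common orthogonal basis $(e_i)$. Their \emph{relative spectrum} and \emph{relative volume} are
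\[
\lambda_i=\log\frac{\|e_i\|'}{\|e_i\|},\qquad \vol(\nm,\nm')=\sum_i\lambda_i .
\]
Both are invariant under extension of the ground field, and $\vol$ satisfies the cocycle rule. The min-max principle states that $\#\{i:\lambda_i\ge t\}$ is the largest dimension of a subspace on which $\nm'\ge e^t\nm$. Thus the spectra interlace under restriction. In particular, restriction to a subspace of codimension $q$ changes $\vol$ by at most $q\max_i|\lambda_i|$.

For $x\in\Omega$, let $\nm_x$ be the norm $s\mapsto|s(x)|$ on $W_m$. For $x\in\Xan$, put
\[
T(x)=\sup_{u\in\cH}\big(\max u-u(x)\big)\in[0,\infty].
\]
We need two known properties of $\Omega$.

\vskip 2mm\noindent\textbf{Maximum principle.} \emph{For $g\in\PL$ there is a finite set $\omega_g\subset\Omega$ such that $\|s\|_{\omega_g,g}=\max_{\Xan}|s|e^{-mg}$ for all $m$ and $s\in W_m$.}

Indeed, $\Xan$ is covered by finitely many affinoid domains on which a fixed power of $|s|e^{-mg}$ is a constant times the absolute value of an analytic function. Their Shilov boundaries are finite and consist of Abhyankar points \cite{Ber,Poi}.

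\vskip 2mm\noindent\textbf{Izumi inequality.} \emph{The function $T$ is finite on $\Omega$. Each $o\in\Omega$ extends to an absolute value $o'$ on $K'(X)$ whose residue field is finitely generated of transcendence degree $n$ over that of $K'$. There is a constant $C_o$ such that}
\begin{equation}\label{izumi}
|s(o')|\le\|s\|_o,\qquad \|s\|_x\le e^{mC_o}|s(o')|\qquad(x\in\Omega,\ s\in W_m\otimes K').
\end{equation}
Indeed, $o$ is a Gauss norm in a suitable transcendence basis, and we choose $o'$ over the same Gauss norm with coefficients in $K'$. Then $o'$ is a Shilov point of a model \cite[Appendix A]{GM}, so it is an atom of the normalized Chambert-Loir measure $\nu$ of an ample model. On an irreducible variety, the submean value property $\max u\le\int u\,d\nu+C$ holds uniformly for $u\in\cH$ \cite[\S1]{BJ23}. Applied over $K'$, it bounds $T(o')$ and hence $T(o)$. Finally, since $X$ is geometrically reduced, sup norms commute with field extension up to factors $e^{O(m)}$ \cite[\S9]{BE}. This gives \eqref{izumi}.
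\vskip 2mm

It follows that $u(y)\le u(x)+T(x)$ for $u\in\bH$ and $x,y\in\Omega$. Fix a base point $o\in\Omega$. By Tychonoff's theorem,
\[
\cP_o=\{\varphi\in\cP:\varphi(o)=0\}\quad\text{is compact.}
\]
This replaces the Blaschke selection theorem. The analogue of the support function of the Wulff shape \eqref{wulff} is
\[
P_\omega g(y)=\sup\Big\{\frac1m\log\frac{|s(y)|}{\|s\|_{\omega,g}}:\ m\ge1,\ s\in W_m\setminus\{0\}\Big\},\qquad y\in\Omega .
\]
It is the supremum of the directed family of functions \eqref{FS} that are at most $g$ on $\omega$, so it is a potential. From the definitions,
\begin{equation}\label{samenorm}
P_\omega g\le g\ \text{ on }\omega,\qquad \nm_{\omega',P_\omega g}=\nm_{\omega,g}\quad\text{for }\omega'\supset\omega .
\end{equation}
If $\varphi$ is a potential, approximation on $\omega\cup\{y\}$ gives $P_\omega\varphi(y)\ge\varphi(y)$. Thus $P_\omega\varphi\ge\varphi$, with equality on $\omega$.

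\begin{lemma}\label{transform}
There is a bounded open convex set $\Delta\subset\R^n$, with normalized Lebesgue measure $\sigma$, and for each pair $(\omega,g)$ a bounded concave function $G_{\omega,g}$ on $\Delta$, with the following properties.
\begin{itemize}
\item[(i)] Let $\lambda_i$ be the relative spectrum of $(\nm_{\omega,g},|\cdot(o')|)$ on $W_m\otimes K'$. Then $N_m^{-1}\sum_i\delta_{\lambda_i/m}$ converges weakly to the law of $G_{\omega,g}$ under $\sigma$.
\item[(ii)] If $\nm_{\omega,g}\ge e^{-mc}\nm_{\omega',h}$ for all $m$, then $G_{\omega,g}\le G_{\omega',h}+c$.
\item[(iii)] $2G_{\omega,(g+h)/2}\big(\frac{\alpha+\beta}2\big)\ge G_{\omega,g}(\alpha)+G_{\omega,h}(\beta)$ for $\alpha,\beta\in\Delta$.
\item[(iv)] $G_{\omega,g}\ge\min_\omega g-C_o$ and $\sup G_{\omega,g}=P_\omega g(o)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following theorem \cite[Th\'eor\`eme 1.12]{Bou}; see also \cite{KK,LM}. If a semigroup $\Gamma\subset\mathbb N\times\Z^n$ generates $\Z^{n+1}$, then $\#\Gamma_m/m^n$ tends to the volume, in $(0,\infty]$, of the convex set $\Delta(\Gamma)=\overline{\bigcup_m\Gamma_m/m}$.

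A flag at a smooth point of a model of the residue field of $o'$ gives a valuation $\val$ of that field onto $\Z^n$, with one-dimensional leaves. Trivialize $L$ by a rational section over $K'$. For $0\ne s\in W_m\otimes K'$, let $\val(s)$ be the value of the reduction of $s/c$, where $c\in K'$ is chosen so that the rational function $s/c$ is a unit at $o'$. For $t\in\R$, consider the semigroup
\[
\Gamma^t=\{(m,\val(s)):\ m\geq 1,\ s\neq0,\ |s(o')|\ge e^{mt}\|s\|_{\omega,g}\}.
\]
In a common orthogonal basis, the reductions that occur here are the nonzero elements of the span of the reductions of those $e_i$ with $\lambda_i\ge mt$. Therefore
\begin{equation}\label{count}
\#\Gamma^t_m=\#\{i:\lambda_i\ge mt\}.
\end{equation}

By \eqref{izumi}, $\Gamma^t$ is empty for $t>P_\omega g(o)$. For $t\le\min g-C_o$ it is the semigroup $\Gamma$ of all pairs $(m,\val(s))$. Since $W_m$ is birational for large $m$, the semigroup $\Gamma$ generates $\Z^{n+1}$. So does $\Gamma^t$ for $t<P_\omega g(o)$: multiply finitely many sections giving generators by a high power of a section satisfying the strict inequality. As $N_m=O(m^n)$, the set $\Delta(\Gamma)$ is bounded, and $N_m\sim cm^n$ with $c>0$. Let $\Delta$ be its interior and put
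\[
G_{\omega,g}(\alpha)=\sup\{t:\alpha\in\Delta(\Gamma^t)\}.
\]
Now (i) follows from \eqref{count}, while (ii) and (iv) follow from the construction. Property (iii) follows from $\|ss'\|_{\omega,(g+h)/2}\le\|s\|_{\omega,g}\|s'\|_{\omega,h}$ for $s,s'$ of equal degree. With $g=h$, it also gives concavity.
\end{proof}

Define $V_\omega(g)=\int G_{\omega,g}\,d\sigma$. By (i) and the cocycle rule,
\begin{equation}\label{V}
V_\omega(g)-V_{\omega'}(h)=\lim_{m\to\infty}\frac{\vol(\nm_{\omega,g},\nm_{\omega',h})}{mN_m}.
\end{equation}
So the choices of $o$, $o'$ and $\val$ change $V_\omega$ only by an additive constant. By (ii) and (iii), $V_\omega$ is nondecreasing and concave on $\R^\omega$, and $V_\omega(g+c)=V_\omega(g)+c$. Both $G_{\omega,g}$ and $V_\omega(g)$ decrease as $\omega$ grows.

\section{The Monge--Amp\`ere measure and variational formula}\label{s3}

We begin with the estimate on which the rest of the paper depends.

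\begin{lemma}\label{second}
There is a constant $C_0\ge1$, depending only on $W$ and $A$, such that
\[
|V_\omega(g+tf)+V_\omega(g-tf)-2V_\omega(g)|\le C_0\,t^2\max_\omega|f|
\]
for all $\omega$, $g\in\R^\omega$, $t>0$ and $f=u-v$ with $u,v\in\bH$.
\end{lemma}

\begin{proof}
Every rational function on $X$ is a quotient of two elements of some $W_m$. Taking a common denominator, we find $\kappa\ge1$ and a nonzero rational section $\xi$ of $\kappa L-A$ with $\xi H^0(A)\subset W_\kappa$. Then $\xi^jH^0(jA)\subset W_{\kappa j}$ for all $j$. We prove the lemma with $C_0=2n\kappa$.

Put $M=\max_\omega|f|$. The left side is at most $2tM$, so we may assume $\kappa t<1$. By continuity we may also assume that $t$ is rational and that
\[
u=\frac1k\max_i(\log|a_i|+c_i),\qquad v=\frac1k\max_j(\log|b_j|+c_j')
\]
belong to $\cH$. Extend the ground field to the completion of $K(Y_i,Z_j)$ for the Gauss norm with $|Y_i|=e^{c_i}$ and $|Z_j|=e^{c'_j}$. Each $x\in\omega$ has a Gauss extension, which is multiplicative and induces the extended norm $\nm_x$. Relative volumes are unchanged. The sections $a=\sum Y_ia_i$ and $b=\sum Z_jb_j$ satisfy $|a(x)|=e^{ku(x)}$ and $|b(x)|=e^{kv(x)}$.

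Take $m$ such that $l=tm/k$ is an integer, and put $r=(a/b)^l$. Then $|r(x)|=e^{mtf(x)}$. Formula \eqref{wulff} makes sense for rational sections, and $\|rs\|_{\omega,h+tf}=\|s\|_{\omega,h}$ for every $h$. Indicating the vector space by a subscript, we get
\[
\vol_{W_m}(\nm_{\omega,g},\nm_{\omega,g-tf})=\vol_{rW_m}(\nm_{\omega,g+tf},\nm_{\omega,g}).
\]
The spaces $W_m$ and $rW_m$ both contain
\[
a^l\xi^{tm}W_{m-\kappa tm}=r\,b^l\xi^{tm}W_{m-\kappa tm}.
\]
Its codimension in each is $N_m-N_{m-\kappa tm}\le(n\kappa t+o(1))N_m$. On each space, the relative spectrum of $(\nm_{\omega,g+tf},\nm_{\omega,g})$ is bounded in absolute value by $mtM$. So the relative volumes of this pair on $W_m$ and on $rW_m$ differ by at most $2(n\kappa t+o(1))N_m\,mtM$. Divide by $mN_m$ and use \eqref{V}.
\end{proof}

\begin{theorem}\label{var}
The function $V_\omega$ is of class $C^1$, and its gradient $\MA_\omega(g)$ is a probability measure on $\omega$. For $f\in\cD$ and $t\in\R$,
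\begin{equation}\label{unif}
0\le t\int f\,d\MA_\omega(g)-\big(V_\omega(g+tf)-V_\omega(g)\big)\le C_0t^2 .
\end{equation}
Moreover,
\begin{equation}\label{sameMA}
\MA_{\omega'}(P_\omega g)=\MA_\omega(g)\qquad\text{for }\omega'\supset\omega .
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{second}, the concave function $V_\omega$ has two-sided derivatives in all directions $f\in\cD$. These directions span $\R^\omega$, because $\PL$ is dense. Hence $V_\omega$ is differentiable, and so of class $C^1$. Its gradient is a probability measure because $V_\omega$ is nondecreasing and $V_\omega(g+c)=V_\omega(g)+c$.

The first inequality in \eqref{unif} is concavity. The second follows from Lemma \ref{second} and the first inequality for $-t$. Finally, by \eqref{samenorm}, we have $V_{\omega'}(P_\omega g+h)\le V_\omega(g+h)$ for all $h\in\R^{\omega'}$, with equality at $h=0$. So the gradients agree at $h=0$.
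\end{proof}

Part (i) of the next lemma plays the role of \cite[Lemma 5.1]{AYY}. Part (ii), like \cite[Lemma 4.8]{AYY}, controls the size of a Wulff shape by its mass.

\begin{lemma}\label{compare}
Let $g,h\in\R^\omega$.
\begin{itemize}
\item[(i)] If $g\le h$ on $S\subset\omega$ and $g\ge h$ on $\omega\setminus S$, then $\MA_\omega(h)(S)\le\MA_\omega(g)(S)$.
\item[(ii)] For $t\in\R$, we have $\sigma(G_{\omega,h}>t)\le\sigma(G_{\omega,g}\ge t)+\MA_\omega(g)(\{g<h\})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\emptyset\ne S\ne\omega$. Let $(e_i)$ be a common orthogonal basis for $(\nm_{\omega\setminus S,g},\nm_{S,g})$, with relative spectrum $\lambda_i$. For $\eta\geq0$ this basis is also orthogonal for $\nm_{\omega,g+\eta1_S}$, and
\[
\|e_i\|_{\omega,g+\eta1_S}=\|e_i\|_{\omega\setminus S,g}\,e^{(\lambda_i-m\eta)_+}.
\]
Therefore
\begin{equation}\label{facet}
V_\omega(g+\eta1_S)-V_\omega(g)=\lim_{m\to\infty}\frac1{N_m}\sum_i\min\{\eta,(\lambda_i/m)_+\}.
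\end{equation}

(i) The cases $S=\emptyset$ and $S=\omega$ are trivial. Otherwise, replacing $g$ by $h$ lowers $\nm_{S,g}$ and raises $\nm_{\omega\setminus S,g}$. By min-max, it lowers the ordered $\lambda_i$. Divide \eqref{facet} by $\eta$ and let $\eta\to0$.

(ii) Put $S=\{g<h\}$ and $\theta=\MA_\omega(g)(S)$. Again the cases $S=\emptyset$ and $S=\omega$ are trivial. For $\eta>0$, the left side of \eqref{facet} is at most $\eta\theta$. So at most $(\theta+o(1))N_m$ of the $\lambda_i$ exceed $m\eta$. On the span of the remaining $e_i$,
\[
\nm_{\omega,g}\le e^{m\eta}\nm_{\omega\setminus S,g}\le e^{m\eta}\nm_{\omega,h}.
\]
Intersect this span with a subspace of largest dimension on which $|\cdot(o')|\ge e^{mt}\nm_{\omega,h}$. Min-max and Lemma \ref{transform}(i) give $\sigma(G_{\omega,g}\ge t-\eta)\ge\sigma(G_{\omega,h}>t)-\theta$. Let $\eta\to0$.
\end{proof}

\begin{lemma}\label{stable}
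Let $g\le h$ on $\omega$, and put $\varepsilon=\int\min\{h-g,1\}\,d\MA_\omega(g)$. Then
\[
d(\MA_\omega(g),\MA_\omega(h))\le(C_0+3)\sqrt\varepsilon .
\]
\end{lemma}

\begin{proof}
Put $w=\min\{h-g,1\}$ and $\nu=\MA_\omega(g+w)$. By concavity,
\[
\int w\,d\nu\le V_\omega(g+w)-V_\omega(g)\le\varepsilon .
\]
We have $g+w\le h$, with equality where $w<1$. At each point $x$ with $w(x)<1$, Lemma \ref{compare}(i) gives $\nu(\{x\})\le\MA_\omega(h)(\{x\})$. Also $\nu(\{w=1\})\le\varepsilon$. So the total variation norm of $\nu-\MA_\omega(h)$ is at most $2\varepsilon$.

For $f\in\cD$ and $t>0$, monotonicity and \eqref{unif} give
\begin{align*}
t\int f\,d\MA_\omega(g)-C_0t^2&\le V_\omega(g+tf)-V_\omega(g)\\
&\le V_\omega(g+w+tf)-V_\omega(g+w)+\varepsilon\le t\int f\,d\nu+\varepsilon .
\end{align*}
Hence $d(\MA_\omega(g),\nu)\le C_0t+\varepsilon/t$. Let $t$ decrease to $\sqrt\varepsilon$, and use $\varepsilon\le1$.
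\end{proof}

For any function $\varphi:\Omega\to\R$, put $G_\varphi=\inf_\omega G_{\omega,\varphi}$. If $G_\varphi$ is finite on $\Delta$, it is concave, and $G_{\omega,\varphi}\to G_\varphi$ locally uniformly by Dini's theorem. Below, all limits under $\int d\sigma$ involve uniformly bounded nets that converge locally uniformly.

\begin{proposition}\label{fullmass}
For a potential $\varphi$, the following are equivalent:
\begin{itemize}
\item[(a)] $\varphi$ has full mass;
\item[(b)] $G_\varphi$ is finite on $\Delta$;
\item[(c)] the net $\MA_\omega(\varphi)$ converges for $d$.
\end{itemize}
In particular, (b) does not depend on the base point.
\end{proposition}

\begin{proof}
(a)$\Rightarrow$(b). Apply Lemma \ref{compare}(ii) with $g=\varphi$ and $h\equiv-t$. By Lemma \ref{transform}(iv),
\[
\sigma(G_{\omega,\varphi}\ge-t-C_o-1)\ge1-\MA_\omega(\varphi)(\{\varphi<-t\}).
\]
Fix $\alpha\in\Delta$. Every convex subset of $\Delta$ whose measure is close enough to $1$ contains $\alpha$. So for some $t$ we have $G_{\omega,\varphi}(\alpha)\ge-t-C_o-1$ for all large $\omega$.

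(b)$\Rightarrow$(c). Let $\omega\subset\omega'$. Put $w=\min\{P_\omega\varphi-\varphi,1\}\in\cD$ and $\varepsilon=\int w\,d\MA_{\omega'}(\varphi)$. Apply \eqref{unif} with $t=\varepsilon/(2C_0)\le1$. Since $\varphi+tw\le\min\{P_\omega\varphi,\varphi+1\}$, we get
\[
\frac{\varepsilon^2}{4C_0}\le V_{\omega'}(\varphi+tw)-V_{\omega'}(\varphi)\le\int\min\{G_{\omega,\varphi}-G_\varphi,1\}\,d\sigma .
\]
The right side is independent of $\omega'$ and tends to $0$ as $\omega$ grows. Apply Lemma \ref{stable} on $\omega'$ to $\varphi\le P_\omega\varphi$ and use \eqref{sameMA}. This shows that the net is Cauchy.

(c)$\Rightarrow$(a). For $t\ge1$, the function $f_t=\min\{(-\varphi/t)_+,1\}$ lies in $\cD$. By \eqref{dD},
\[
\MA_{\omega'}(\varphi)(\{\varphi<-t\})\le\int f_t\,d\MA_\omega(\varphi)+d(\MA_{\omega'}(\varphi),\MA_\omega(\varphi)).
\]
Choose $\omega$ so that the last term is small for all $\omega'\supset\omega$, and let $t\to\infty$.
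\end{proof}

Thus $\MA(\varphi)$ is defined for every potential of full mass. We now compare it with the earlier definitions. For a bounded function $f$, put
\[
V(\varphi+f,\varphi)=\lim_\omega\big(V_\omega(\varphi+f)-V_\omega(\varphi)\big)=\int(G_{\varphi+f}-G_\varphi)\,d\sigma .
\]
This is the signed volume between two unbounded convex sets, the subgraphs of $G_{\varphi+f}$ and $G_\varphi$. It is finite even when $G_\varphi$ is not integrable.

\begin{proposition}\label{agree}
Let $\varphi$ be a potential of full mass.
\begin{itemize}
\item[(i)] $\frac{d}{dt}\big|_{t=0}V(\varphi+tf,\varphi)=\int f\,d\MA(\varphi)$ for all $f\in C(\Xan)$.
\item[(ii)] If a net of potentials $\varphi_i$ decreases to $\varphi$, then the $\varphi_i$ have full mass and $\MA(\varphi_i)\to\MA(\varphi)$ weakly.
\item[(iii)] Suppose that $L$ is ample, $W$ is its section ring, and $\varphi$ defines a continuous psh metric. Then $(L^n)\MA(\varphi)$ is the Chambert-Loir measure of that metric.
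\end{itemize}
\end{proposition}

\begin{proof}
Let $f=u-v$ with $u,v\in\cH$ and $|f|\le1$. Passing to the limit in \eqref{unif} gives
\begin{equation}\label{unif2}
\Big|V(\varphi+tf,\varphi)-t\int f\,d\MA(\varphi)\Big|\le C_0t^2 .
\end{equation}
This proves (i) on $\PL$. The general case follows because $V(\varphi+f,\varphi)$ is $1$-Lipschitz in $f$.

In (ii), $G_{\varphi_i}\ge G_\varphi$ is finite. Interchanging two infima shows that $G_{\varphi_i+tf}$ decreases to $G_{\varphi+tf}$. Hence $V(\varphi_i+tf,\varphi_i)\to V(\varphi+tf,\varphi)$ for each $t$, and \eqref{unif2} gives the claim.

In (iii), $(L^n)V(\varphi+tf,\varphi)$ is the relative volume of the two metrics, defined through sup norms on $\Xan$ as in \cite{BGM}. This follows from \eqref{V}, the maximum principle and the density of $\PL$. By \cite[Theorem A]{BGM}, its derivative at $t=0$ is the integral of $f$ against the Chambert-Loir measure.
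\end{proof}

For a psh function $\varphi$ of finite energy in an ample class, the numbers $V_\omega(\varphi)$ are bounded below. Since $G_{\omega,\varphi}\le\varphi(o)$ when $o\in\omega$, Chebyshev's inequality and the convexity argument in (a)$\Rightarrow$(b) show that $\varphi$ has full mass. By (ii) and (iii), our operator therefore extends those of \cite{BFJ15,BJ22}.

\section{Existence of solutions to the non-Archimedean Minkowski problem}\label{s4}

\subsection{The variational problem for measures of bounded size}

For a Radon probability measure $\mu$, put
\[
T(\mu)=\sup_{u\in\cH}\Big(\max u-\int u\,d\mu\Big).
\]
The condition $T(\mu)<\infty$ takes the place of compact support in \cite{AYY}. Approximate maximizers will be enough for us.

\begin{lemma}\label{optimize}
If $T(\mu)<\infty$, then $\mu$ is a $d$-limit of measures $\MA_{\omega_g}(g)$ with $g\in\PL$.
\end{lemma}

\begin{proof}
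For $g\in\PL$ and $\omega\supset\omega_g$, the norm $\nm_{\omega,g}$ does not depend on $\omega$. So neither does $V_\omega(g)$. Nor does $\MA_\omega(g)$, because $V_\omega(g+h)\le V_{\omega_g}(g+h)$ with equality at $h=0$. Consider the functional
\[
\Phi(g)=V_{\omega_g}(g)-\int g\,d\mu ,
\]
which is invariant under addition of constants.

We first bound $\Phi$ from above. Let $b=P_{\omega_g}g(o)$. By Lemma \ref{transform}(iv), $V_{\omega_g}(g)\le b$. There is a function $\psi$ of the form \eqref{FS} with $\psi(o)\ge b-1$ and $\psi\le g$ on $\omega_g$, hence on $\Xan$. Then $u=\max\{\psi,\min g\}$ lies in $\cH$ and $u\le g$. Thus $\int g\,d\mu\ge b-1-T(\mu)$, and $\Phi\le T(\mu)+1$.

Given a rational $t>0$, choose $g$ with $\Phi(g)\ge\sup\Phi-t^2$. Let $f=u-v$ with $u,v\in\cH$ and $|f|\le1$. By \eqref{unif} on $\omega_g\cup\omega_{g+tf}$,
\[
t^2\ge\Phi(g+tf)-\Phi(g)\ge t\int f\,d(\MA_{\omega_g}(g)-\mu)-C_0t^2 .
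\]
Hence $d(\MA_{\omega_g}(g),\mu)\le(C_0+1)t$.
\end{proof}

\subsection{The Minkowski problem for non-pluripolar measures}

The next lemma provides the exhaustion. It is modelled on the decomposition of non-pluripolar measures in the complex case \cite{Ceg,GZ}.

\begin{lemma}\label{exhaust}
Let $\mu$ be non-pluripolar and $0<\varepsilon<1$. There is a Radon probability measure $\mu'\le\mu/(1-\varepsilon)$ with $T(\mu')<\infty$ and $d(\mu,\mu')\le2\varepsilon$.
\end{lemma}

\begin{proof}
Let $\mathcal C=\{u\in\cH:u\le0,\ u(o)\ge-T(o)\}$. This set contains every $u\in\cH$ with $\max u=0$, and its uniform closure is convex.

We claim that there is $\tau>0$ with $\mu(u<-\tau)\le\varepsilon$ for all $u\in\mathcal C$. If not, choose $u_j\in\mathcal C$ with $\mu(u_j<-2^j)>\varepsilon$. The partial sums of $u=\sum_{j\ge1}2^{-j}u_j$ decrease and lie in $\cH$, and $u(o)$ is finite. But $u=-\infty$ on $\limsup_j\{u_j<-2^j\}$, which has measure at least $\varepsilon$. This contradicts the hypothesis on $\mu$.

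Let $\mathcal R$ be the set of $\rho\in L^\infty(\mu)$ with $0\le\rho\le1$ and $\int\rho\,d\mu\ge1-\varepsilon$. It is convex and weak-$*$ compact. The choice $\rho=1_{\{u\ge-\tau\}}$ shows that $\min_{\rho\in\mathcal R}\int(-u)\rho\,d\mu\le\tau$ for $u\in\mathcal C$. The same bound then holds on the closure of $\mathcal C$. By the minimax theorem, one $\rho\in\mathcal R$ satisfies $\int(-u)\rho\,d\mu\le\tau$ for all $u\in\mathcal C$. Take $\mu'=\rho\mu/\int\rho\,d\mu$. Then $T(\mu')\le\tau/(1-\varepsilon)$, and $\mu-\mu'$ has total variation norm at most $2\varepsilon$.
\end{proof}

We now show that no mass is lost in the limit.

\begin{lemma}\label{limit}
Suppose that $\mu_j=\MA_{\omega_j}(g_j)$ converges to $\mu$ for $d$. Add constants to the $g_j$ so that $\varphi_j=P_{\omega_j}g_j$ lies in $\cP_o$. Then every cluster point $\varphi$ of $(\varphi_j)$ has full mass and satisfies $\MA(\varphi)=\mu$.
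\end{lemma}

\begin{proof}
Fix $i$ and $\omega\supset\omega_i$. The function $w_j=\min\{P_\omega\varphi_j-\varphi_j,1\}$ lies in $\cD$ and vanishes on $\omega$, hence on the support of $\mu_i$. By \eqref{dD}, $\int w_j\,d\mu_j\le d(\mu_j,\mu_i)$.

Apply Lemma \ref{stable} on $\omega\cup\omega_j$ to $\varphi_j\le P_\omega\varphi_j$. By \eqref{sameMA}, the two measures involved are $\mu_j$ and $\MA_\omega(\varphi_j)$. Thus
\[
d(\mu_j,\MA_\omega(\varphi_j))\le(C_0+3)\,d(\mu_j,\mu_i)^{1/2}.
\]
A subsequence of $(\varphi_j)$ converges to $\varphi$ on the finite set $\omega$, and $\MA_\omega$ is continuous. Hence
\[
d(\mu,\MA_\omega(\varphi))\le(C_0+3)\,d(\mu,\mu_i)^{1/2}\qquad\text{for all }\omega\supset\omega_i .
\]
So $\MA_\omega(\varphi)\to\mu$ for $d$, and $\varphi$ has full mass by Proposition \ref{fullmass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $\mu$ be non-pluripolar. Lemmas \ref{exhaust} and \ref{optimize} give a sequence as in Lemma \ref{limit}. Since $\cP_o$ is compact, it has a cluster point, which solves the equation.

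Conversely, let $\mu=\MA(\varphi)$ with $\varphi$ of full mass. Let $u\not\equiv-\infty$ be the limit of a decreasing net $(u_i)$ in $\cH$. We may assume $u_i\le0$. Note that $u_i\ge\sup u-T$ on $\Omega$. Put $\nu=\MA_\omega(\varphi)$. For each integer $t\ge1$,
\[
\int\max\{u_i/t,-1\}\,d\mu\ge\frac1t\Big(\sup u-\int T\,d\nu\Big)-d(\mu,\nu).
\]
As $\mu$ is Radon, the left side decreases to $\int\max\{u/t,-1\}\,d\mu$, which is at most $-\mu(u=-\infty)$. Letting $t\to\infty$ gives $\mu(u=-\infty)\le d(\mu,\nu)$. The right side tends to $0$ as $\omega$ grows.
\end{proof}

\begin{remark}\label{psh}
Let $K$ be algebraically closed and trivially valued, let $X$ be unibranch, and let $W$ be the section ring of $L$. Then potentials are exactly the restrictions to $\Omega$ of the $L$-psh functions of \cite{BJ22}.

Indeed, an $L$-psh function is a potential by \cite[Theorem 4.15]{BJ22} and the bigness of $L$. Conversely, the envelope property holds by \cite[Theorem A]{FHX}. So the normalized $L$-psh functions form a compact set for pointwise convergence on divisorial points \cite[Theorem 5.11]{BJ22}. Hence a potential agrees with an $L$-psh function at those points. To get agreement at any $x\in\Omega$, apply Lemma \ref{optimize} to $\delta_x$. The constants defining $g$ may be taken rational, and then $\omega_g$ consists of divisorial points. Now apply \eqref{dD} to the truncated difference of the two functions.

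In the setting of \cite{BFJ15}, the same identification follows from the regularization and compactness theorems of \cite{BFJ16}.
\end{remark}

\section{Uniqueness of solutions to the non-Archimedean Minkowski problem}\label{s5}

We add a constant to one solution so that the two agree at the base point. We then compare their masses on the set where one exceeds the other. Two preliminary facts are needed.

\begin{lemma}\label{prep}
\begin{itemize}
\item[(i)] If $\varphi$ is a potential of full mass, then $\sup G_\varphi=\varphi(o)$.
\item[(ii)] If $g,h\in\R^\omega$ and $f=\min\{(h-g)_+,1\}$, then
\[
\int f\,d\MA_\omega(h)\le\int f\,d\MA_\omega(g+f)\le\int f\,d\MA_\omega(g).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $o\in\omega$, then $\sup G_{\omega,\varphi}=P_\omega\varphi(o)=\varphi(o)$. Fix $\beta\in\Delta$ and $0<\eta<1$. By concavity, the maximum of $G_{\omega,\varphi}$ on the compact set $(1-\eta)\overline\Delta+\eta\beta\subset\Delta$ is at least $(1-\eta)\varphi(o)+\eta G_\varphi(\beta)$. By uniform convergence, the same holds for $G_\varphi$. Let $\eta\to0$.

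(ii) For $0<c<1$ we have $g+f\le h$ on $S=\{f>c\}$, and $g+f\ge h$ on its complement. Apply Lemma \ref{compare}(i) and integrate in $c$ to get the first inequality. The second follows from the concavity of $V_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
By Proposition \ref{fullmass}, $\delta_\omega=d(\MA_\omega(\varphi),\MA_\omega(\psi))$ tends to $0$. Choose any base point $o\in\Omega$, and add constants so that $\varphi(o)=\psi(o)=0$. Put
\[
f=\min\{(\psi-\varphi)_+,1\}\in\cD,\qquad k_\omega(t)=V_\omega(\varphi+tf),\qquad G_t=G_{\varphi+tf}
\]
for $0\le t\le1$. Since $G_0\le G_t\le G_0+t$, each $G_t$ is finite and concave.

By Lemma \ref{prep}(ii) and \eqref{dD}, $k_\omega'(0)-k_\omega'(1)\le\delta_\omega$. As $k_\omega$ is concave, it follows that
\[
0\le2k_\omega(1/2)-k_\omega(0)-k_\omega(1)\le\delta_\omega .
\]
In the limit, $\int(2G_{1/2}-G_0-G_1)\,d\sigma=0$. The integrand is continuous and nonnegative, so it vanishes. Lemma \ref{transform}(iii) now gives, for $\alpha\in\Delta$ and small $\gamma\in\R^n$,
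\[
G_0(\alpha+\gamma)+G_1(\alpha-\gamma)\le2G_{1/2}(\alpha)=G_0(\alpha)+G_1(\alpha).
\]
Hence $\nabla G_0=\nabla G_1$ wherever both exist. So $G_1-G_0$ is a nonnegative constant.

By Lemma \ref{prep}(i), $\sup G_0=0$. By Lemma \ref{transform}(iv), $\sup G_1\le(\varphi+f)(o)=0$. Therefore $G_1=G_0$, and
\[
\int f\,d\MA_\omega(\varphi)=k_\omega'(0)\le k_\omega(1)-k_\omega(0)+\delta_\omega\longrightarrow0 .
\]
Exchange $\varphi$ and $\psi$, and use \eqref{dD} once more. In terms of the original difference $u=\psi-\varphi$, we obtain
\[
\int\min\{|u-u(o)|,1\}\,d\MA_\omega(\varphi)\longrightarrow0 .
\]
This holds for every $o\in\Omega$, and the probability measures $\MA_\omega(\varphi)$ do not depend on $o$. By the triangle inequality, $u(o)$ does not depend on $o$.
\end{proof}

\begin{corollary}\label{cont}
The map that sends a non-pluripolar probability measure to its solution in $\cP_o$ is continuous for $d$, and hence for total variation.
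\end{corollary}

\begin{proof}
Let $\mu_j\to\mu$, with solutions $\varphi_j,\varphi\in\cP_o$, and fix $x\in\Omega$. Choose $\omega_j\supset\{o,x\}$ with $d(\MA_{\omega_j}(\varphi_j),\mu_j)<1/j$. By Lemma \ref{limit} and Theorem \ref{unique}, $\varphi$ is the only cluster point of $P_{\omega_j}\varphi_j$ in the compact set $\cP_o$. Hence $\varphi_j(x)=P_{\omega_j}\varphi_j(x)\to\varphi(x)$.
\end{proof}

We now define the values of a potential almost everywhere. Let $\mu$ be a non-pluripolar probability measure. It is a $d$-limit of measures $\nu$ with finite support in $\Omega$. For $u,v\in\cH$, \eqref{trunc} gives
\[
\int\min\{|u-v|,1\}\,d\mu\le\int|u-v|\,d\nu+2d(\mu,\nu).
\]
So the map $\cH\to L^0(\mu)$ is uniformly continuous, from pointwise convergence on $\Omega$ to convergence in measure. It therefore extends uniquely to a continuous map $\bH\to L^0(\mu)$. The extension respects maxima and addition of constants. It is also compatible with replacing $\mu$ by a measure absolutely continuous with respect to $\mu$. By passage to the limit, \eqref{dD} holds for this $\mu$, finitely supported $\nu$, and $f$ of the form \eqref{trunc}.

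\begin{proof}[Proof of Theorem \ref{twist}]
Each $\varphi\in\cP_o$ is at most $T(o)$. So the map
\[
\varphi\longmapsto\frac{e^{p\varphi}\mu}{\int e^{p\varphi}\,d\mu}
\]
is continuous from $\cP_o$ to the non-pluripolar probability measures with the total variation norm. Compose it with the map of Corollary \ref{cont}. The result is a continuous self-map of the compact convex set $\cP_o$. By the Schauder--Tychonoff theorem it has a fixed point $\varphi$. Then $\MA(\varphi)=ce^{p\varphi}\mu$ for some $c>0$, and $\varphi+p^{-1}\log c$ is a solution.

Let $\varphi,\psi$ be two solutions and put $f=\min\{(\psi-\varphi)_+,1\}$. Passing to the limit in Lemma \ref{prep}(ii) gives
\[
\int f\,(e^{p\psi}-e^{p\varphi})\,d\mu\le0 .
\]
Thus $\psi\le\varphi$ almost everywhere, and by symmetry $\psi=\varphi$ almost everywhere. So $\MA(\psi)=\MA(\varphi)$. By Theorem \ref{unique}, $\psi-\varphi$ is a constant, which must be zero.
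\end{proof}

We end with a domination principle. Its consequences correspond to the fact that a compactly supported measure gives a $C$-full solution in \cite[Theorem 1.1]{AYY}.

\begin{corollary}\label{bounded}
Let $\varphi$ be a potential of full mass, and put $\mu=\MA(\varphi)$.
\begin{itemize}
\item[(i)] If a potential $\psi$ satisfies $\psi\le\varphi$ $\mu$-almost everywhere, then $\psi\le\varphi$ on $\Omega$.
\item[(ii)] If $\mu$ is concentrated on the compact set $\{T\le\tau\}$, then $\varphi$ has minimal singularities. More precisely, $\psi-\sup\psi\le\varphi-\sup\varphi+\tau$ for every potential $\psi$.
\item[(iii)] If $\mu$ has finite support $\omega\subset\Omega$, then $\varphi=P_\omega\varphi$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) The potential $\chi=\max\{\varphi,\psi\}$ has full mass, because $G_\chi\ge G_\varphi$. By hypothesis, $\int\min\{\chi-\varphi,1\}\,d\MA_\omega(\varphi)\to0$. Let $\eta>0$ and $o\in\omega$. Apply Lemma \ref{compare}(ii) with $g=\varphi$, $h=\chi-\eta$ and $t=\varphi(o)+\eta$. Since $G_{\omega,\varphi}\le\varphi(o)$, we get
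\[
\sigma(G_\chi>\varphi(o)+2\eta)\le\MA_\omega(\varphi)(\{\chi>\varphi+\eta\})\longrightarrow0 .
\]
By Lemma \ref{prep}(i), $\chi(o)\le\varphi(o)$. The base point $o$ was arbitrary.

(ii) For $y\in\Omega$, every $u\in\cH$ satisfies $u\ge u(y)-\tau$ almost everywhere. The same then holds for $\varphi$. So $\varphi\ge\sup\varphi-\tau$ almost everywhere, and (i) applies to $\psi-\sup\psi+\sup\varphi-\tau$.

(iii) Apply (i) to $\psi=P_\omega\varphi$, which dominates $\varphi$ and equals it on $\omega$.
\end{proof}

\end{document}
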